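\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}

\title{Exotic Stein manifolds with vanishing symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct infinitely many finite type Stein manifolds
diffeomorphic to $\R^{2n}$ whose symplectic homology vanishes over $\Z$.
None of them embeds symplectically in another, and their contact boundaries
are pairwise distinct.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Stein manifold with exhausting plurisubharmonic function $\phi$ carries the
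symplectic form $-dd^c\phi$. It has finite type if $\phi$ has finitely many
critical points. We take the Liouville flow to be complete, so a finite type
Stein manifold is the completion $\widehat W$ of a Stein domain $W$, and
deformation equivalent ones are symplectomorphic. We call it \emph{exotic} if
it is diffeomorphic to $\R^{2n}$ and not symplectomorphic to $\C^n$.

McLean \cite{McL} found infinitely many exotic Stein manifolds for each
$n\geq4$, and told them apart by counting idempotents in symplectic homology.
We show that there are infinitely many for which symplectic homology is zero,
as it is for $\C^n$. A \emph{contact type embedding} of a cooriented contact
manifold into a symplectic manifold is an embedding as a hypersurface, near
which some primitive of the symplectic form restricts to a positive contact
form. We write $\natural$ for the end connected sum.

\begin{theorem}\label{thm:main}
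Let $n\geq3$. There are Stein domains $X_p$ diffeomorphic to the closed
$2n$-ball, indexed by the primes $p>n$, with the following properties.
\begin{enumerate}
\item The wrapped Fukaya category of $X_p$ is zero, and $SH_*(X_p;\Z)=0$.
\item If $\ell_1,\dots,\ell_j$ are all different from $p$, then
$\partial X_p$ has no contact type embedding into the completion of
$X_{\ell_1}\natural\cdots\natural X_{\ell_j}$.
\end{enumerate}
In particular the boundaries $\partial X_p$ are pairwise non-contactomorphic,
and no $\widehat X_p$ embeds symplectically into another one or into $\C^n$.
\end{theorem}

The range of $n$ is optimal, because there are no exotic finite type Stein
manifolds for $n\leq2$ (see the introduction of \cite{SS}). There are two
corollaries, which are proved at the end of this section.

\begin{corollary}\label{cor:continuum}
For each $n\geq3$ there is a continuum of pairwise non-symplectomorphic
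Stein manifolds diffeomorphic to $\R^{2n}$ with vanishing symplectic homology.
\end{corollary}

\begin{corollary}\label{cor:general}
Let $Z$ be a connected flexible Weinstein domain of dimension $2n\geq6$.
\begin{enumerate}
\item If $c_1(Z)=0$, then $Z$ is almost symplectomorphic to a Stein domain
which has vanishing symplectic homology and is not homotopic to a flexible
domain.
\item If $Z$ embeds symplectically in $\C^n$, then it is almost
symplectomorphic to infinitely many Stein domains with vanishing symplectic
homology whose completions are pairwise non-symplectomorphic.
\end{enumerate}
\end{corollary}

By \cite[\S7]{EM}, part (2) applies to the flexible structure on $T^*Q$ for
any closed $n$-manifold $Q$ with a totally real embedding in $\C^n$.

The first exotic Stein manifolds are due to Seidel and Smith \cite{SS}.
McLean's theorem has since been extended to dimension $6$ and to other
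underlying manifolds; see \cite{AS2} and \cite[Chapter 17]{CE}. In high
dimensions, Abouzaid and Seidel \cite{AS2} and Lazarev and Sylvan \cite{LS}
have examples whose symplectic homology vanishes in prescribed
characteristics but not over $\Z$, and \cite{AS2} also gives uncountably many
examples of infinite type. Murphy and Siegel \cite{MS} found non-flexible
Weinstein domains with vanishing symplectic homology. These are detected by
twisting the theory with a cohomology class, which cannot be done on a ball.
As far as we know, no exotic Stein manifold with vanishing integral symplectic
homology was known in any dimension.

We do not prove the conclusion of Corollary \ref{cor:general}(2) for arbitrary
$Z$. Also, since our examples do not embed in $\C^n$, they leave open whether
the standard ball has an exotic Weinstein ball as a subdomain (compare
\cite[\S1.1]{Laz2}).

\subsection{Sketch of the proof of the main theorem}

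We detect $X_p$ through a second filling of its boundary. The following
theorem supplies both fillings.

\begin{theorem}\label{thm:twins}
Let $\Sigma$ be a Weinstein domain diffeomorphic to the ball of dimension
$2n\geq6$. There are Weinstein domains $X$ and $X'$, both diffeomorphic to the
ball, such that:
\begin{enumerate}
\item $X$ is a Weinstein subdomain of $\Sigma$, and $\Sigma$ is a Weinstein
subdomain of $X'$;
\item $\partial X$ and $\partial X'$ are contactomorphic;
\item the wrapped Fukaya category of $X$ is zero, and $SH_*(X;\Z)=0$.
\end{enumerate}
\end{theorem}

If $SH_*(\Sigma)\neq0$ then $SH_*(X')\neq0$ by Viterbo transfer. So the
boundary of a contractible Stein domain does not determine whether its
symplectic homology vanishes. This contrasts with Zhou's theorem \cite{Zhou}
for asymptotically dynamically convex boundaries.

To prove Theorem \ref{thm:twins} we consider two Lagrangian disks in $\Sigma$.
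Removing the first kills the wrapped Fukaya category, while removing the
second leaves a copy of $\Sigma$ behind. Their boundaries are different
Legendrian spheres. We show that the two disks can be prolonged by Lagrangian
concordances until their boundaries coincide (Theorem \ref{thm:upper}). The
complements of the prolonged disks then have the same contact boundary, and we
turn them into balls by attaching flexible handles.

We apply this to a ball $\Sigma_p$ made by attaching flexible handles to
\[
\bigl(\C^2\setminus\{x^2=y^{p+2}\}\bigr)\times(\C^*)^{n-2}.
\]
It contains a Lagrangian torus whose Maslov numbers are all divisible by $2p$,
and so the second filling $X_p'$ does too. On the other hand, $\Sigma_\ell$
embeds in a sphere bundle, away from two sections, and the bundle can be
twisted by any multiple $r$ of $\ell$. If $\partial X_p$ embedded in $X_\ell$,
we could implant $X_p'$ in this bundle. The result would still be covered by
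holomorphic spheres. Breaking one of them along the torus produces a loop of
Maslov number close to $2r$, which is impossible for a suitable $r$.

Several of these ideas have predecessors. Lazarev \cite{Laz2} proved that
contact manifolds have common upper bounds under Weinstein cobordism, and used
extra fillings to recognise exotic balls. His construction gives no control on
the symplectic homology of the enlarged domains. Theorem \ref{thm:upper} gives
that control, because its concordances lie in the symplectization. Finding an
upper bound by doing two sets of surgeries at once is the method of Sabloff,
Vela-Vick and Wong \cite{SVW} for Legendrian links. Localizing the wrapped
category by removing disks is the method of \cite{LS}. The family of spheres
is used as in the Eliashberg--Floer--McDuff theorem \cite{McD}, and the bound
on Maslov numbers follows Viterbo \cite{Vit} and Cieliebak and Mohnke
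\cite{CM}.

\begin{proof}[Proof of Corollary \ref{cor:continuum}]
For a non-empty set $S$ of primes greater than $n$, let $X_S$ be the complete
Weinstein manifold formed by the end connected sum of the $X_\ell$ with
$\ell\in S$. It is an increasing union of balls, so it is diffeomorphic to
$\R^{2n}$. It is symplectomorphic to a Stein manifold by
\cite[Theorem 13.5, Proposition 11.8]{CE}. Finite sums have zero symplectic
homology by \cite{Cie}, hence so does $X_S$, whose symplectic homology is the
inverse limit of theirs. A compact hypersurface of $X_S$ lies in the
completion of a finite sum. So $\partial X_p$ has a contact type embedding in
$X_S$ exactly when $p\in S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
If $X$ is a ball with $SH_*(X)=0$, then $Z\natural X$ is almost
symplectomorphic to $Z$, and $SH_*(Z\natural X)=0$ by \cite{Cie,MS}.

For (1), apply Theorem \ref{thm:twins} to a ball with non-zero symplectic
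homology \cite{McL,AS2}. The boundary of $Z\natural X$ also bounds
$Z\natural X'$, whose symplectic homology is not zero. By \cite{Zhou}, all
Weinstein fillings of a flexibly fillable contact manifold with $c_1=0$ have
zero symplectic homology. Hence $Z\natural X$ is not homotopic to a flexible
domain.

For (2), place a small copy of $Z$ in a Darboux ball in
$\widehat X_\ell\setminus X_\ell$ and join it to $X_\ell$ along an arc. This
embeds $Z\natural X_\ell$ in $\widehat X_\ell$. So $\partial X_p$ has a
contact type embedding in the completion of $Z\natural X_\ell$ only when
$p=\ell$.
\end{proof}

\subsection{Notation}
\begin{enumerate}
\item $n\geq3$ and $m=n-1$.
\item A \emph{ball} is a Weinstein domain diffeomorphic to the closed
$2n$-ball.
\item $W'\hookrightarrow W$ means that the Liouville domain $W'$ has an exact
symplectic embedding into $\widehat W$.
\item $\W(W)$ is the derived wrapped Fukaya category of $W$.
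\item Trivializations of tangent bundles are complex trivializations.
\end{enumerate}

\section{Background}

\subsection{Weinstein domains}

Our reference is \cite{CE}. Every Weinstein structure is homotopic to one that
comes from a Stein structure, so it is enough to construct Weinstein domains.
A homotopy of Liouville domains induces a contactomorphism of the boundaries
and an exact symplectomorphism of the completions. We do not distinguish
between homotopic domains. Thus $W'$ is a \emph{subdomain} of $W$ if $W$ is
homotopic to $W'\cup C$ for a Weinstein cobordism $C$. In that case
$W'\hookrightarrow W$. The relation $\hookrightarrow$ is transitive, and the
Liouville flow shrinks any compact subset of $\widehat W$ into $W$. A
contractible Weinstein domain of dimension $2n\geq6$ has simply connected
boundary, so it is a ball by the $h$-cobordism theorem.

In the next two theorems the negative boundary may be empty. Homotopies are
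fixed there up to scaling.

\begin{theorem}[{\cite[Chapters 13 and 14]{CE}}]\label{thm:flex}
Let $C$ be a cobordism of dimension $2n\geq6$ with a handle decomposition of
indices at most $n$. Fix a Weinstein structure near $\partial_-C$, and a
homotopy class of non-degenerate $2$-forms extending it. This class contains a
flexible Weinstein structure. Any two such structures are Weinstein homotopic,
up to a diffeomorphism fixed near $\partial_-C$.
\end{theorem}

\begin{theorem}[{Lazarev \cite[Theorem 1.5 and \S3]{Laz1}}]\label{thm:laz}
Every Weinstein cobordism of dimension $2n\geq6$ is homotopic to $F\cup C'$,
where $F$ is flexible, and $C'$ is smoothly trivial and consists of one handle
of index $n-1$ and one of index $n$.
\end{theorem}

We deduce the following from these in Appendix \ref{app:flex}.

\begin{lemma}\label{lem:embed}
Let $U$ be a Weinstein domain of dimension $2n\geq 6$, possibly disconnected,
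with $H^n(U;\Z)=0$. Let $\Sigma=U\cup F$ be a ball with $F$ flexible, and let
$P=U\cup C$ be a connected Weinstein domain. Suppose that the inclusion
$U\to P$ is null-homotopic, and that $TP$ and $T\Sigma$ have trivializations
which are homotopic over $U$. Then $\Sigma\hookrightarrow P$.
\end{lemma}

\subsection{Legendrians and regular cobordisms}\label{sec:legbackground}

Let $Y$ be a simply connected contact manifold of dimension $2m+1\geq5$. Our
Legendrians in $Y$ are closed, connected, orientable and parametrized. A
generic regular homotopy between embeddings has finitely many double points.
Their signed count, taken modulo $2$ if $m$ is even, is its \emph{index}. The
index is additive and changes sign when the homotopy is reversed. We use two
facts from \cite[Chapter 7]{CE}.
\begin{enumerate}
\item[(L1)] Two Legendrian embeddings are formally Legendrian isotopic if and
only if they are joined by a Legendrian regular homotopy of index zero. One
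direction is Gromov's $h$-principle for Legendrian immersions, and the other
is the Whitney trick.
\item[(L2)] Formally isotopic loose Legendrians are Legendrian isotopic. This
is Murphy's theorem \cite{Mur}.
\end{enumerate}

A Lagrangian cobordism $C$ in the trivial Weinstein cobordism $Y\times[0,1]$
is \emph{regular} if the Weinstein structure can be homotoped, keeping $C$
Lagrangian, until the Liouville field is tangent to $C$. Traces of Legendrian
isotopies are regular, and so are concatenations of regular cobordisms. If $C$
is regular, then $Y\times[0,1]$ is homotopic to a cobordism obtained by first
attaching $T^*C$ and then attaching handles away from $\partial_+C$; see
\cite[\S2]{EGL} and \cite[\S2.1]{DRG}. A \emph{concordance} is a cobordism
identified with a product, compatibly with the parametrizations of its ends.
For a concordance the attachment of $T^*C$ changes nothing. This gives:
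\begin{enumerate}
\item[(L3)] Suppose there is a regular concordance from $\Lambda_-$ to
$\Lambda_+$. Then there is a Weinstein cobordism $A$ with $\partial_-A=Y$
which is homotopic to the trivial cobordism, and whose handles are attached
away from $\Lambda_-$. Moreover, some contactomorphism $\partial_+A\to Y$
takes the surviving copy of $\Lambda_-$ to $\Lambda_+$.
\end{enumerate}

We write $(x,y,z)$ for the coordinates on $J^1\R^m$, so that fronts lie in
$(x,z)$-space. If $0$ is a regular value of $g:\R^m\to\R$, let $\Lambda(g)$ be
the Legendrian with front $\{z=\pm g(x)^{3/2},\ g(x)\geq0\}$.
\begin{enumerate}
\item[(L4)] Let $g_u$, $u\in[0,1]$, be an increasing family, independent of
$u$ outside a compact set, in which $\{g_u\geq0\}$ changes by the attachment
of one handle. Then there is a Lagrangian cobordism from $\Lambda(g_0)$ to
$\Lambda(g_1)$. It is diffeomorphic to the double of $\{(x,u):g_u(x)\geq0\}$
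along $\{g_u(x)=0\}$. The construction is local, so it can be implanted in any
contact manifold, and the resulting cobordism is regular.
\end{enumerate}
This is the elementary cobordism of Legendrian ambient surgery \cite{DR,BST}.
Its regularity in all dimensions is proved in \cite[\S3.2]{DRG}; see also
\cite[\S2.1]{BRW}.

The next theorem is new, and is proved in Section \ref{sec:upper}.

\begin{theorem}\label{thm:upper}
Let $\Lambda_1$ and $\Lambda_2$ be formally isotopic Legendrian spheres in a
simply connected contact manifold $Y$ of dimension at least $5$. Then there is
a Legendrian sphere $\Lambda\subset Y$ with regular concordances from
$\Lambda_1$ to $\Lambda$ and from $\Lambda_2$ to $\Lambda$.
\end{theorem}

\subsection{Wrapped Floer theory}

We need four properties of the wrapped Fukaya category of a Weinstein domain
$W$. The term co-core refers to handles of index $n$.
\begin{enumerate}
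\item[(W1)] The co-cores generate $\W(W)$ \cite{CDGG,GPS}. The open-closed map
from its Hochschild homology to symplectic cohomology is an isomorphism
\cite[Theorem 1.4]{CDGG}.
\item[(W2)] An exact Lagrangian which is cylindrical at infinity and disjoint
from the skeleton is a zero object \cite[\S7]{CDGG}.
\item[(W3)] If $W=W'\cup C$ with $W'$ and $C$ Weinstein, then Viterbo
restriction identifies $\W(W')$ with the quotient of $\W(W)$ by the co-cores
of $C$ \cite[Proposition 11.2]{GPS}.
\item[(W4)] If $C$ is flexible, then its co-cores are zero objects, so
$\W(W)\simeq\W(W')$ \cite{BEE,EL}; see also \cite{LS}.
\end{enumerate}
If $\W(W)=0$, then (W1) shows that symplectic homology vanishes over every
field. It then vanishes over $\Z$ by the universal coefficient theorem.

\subsection{Taut tori and ruled domains}\label{sec:ruled}

\begin{defn}
A Lagrangian torus $L\subset\widehat W$ is \emph{taut} if it lies in the
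interior of an exactly embedded Liouville domain $U\subset\widehat W$, and no
two distinct elements of $\pi_1(L)$ are conjugate in $\pi_1(U)$.
\end{defn}

The torus itself need not be exact. A trivialization of $TW$ gives a Maslov
class $\mu:\pi_1(L)\to\Z$, which is canonical if $W$ is a ball. Our tori come
from the following lemma, proved in Section \ref{sec:knot}. Let $p$ be a
positive odd integer. Put $f=x^2-y^{p+2}$, and let $S^1$ act on $\C^2$ with
weights $(p+2,2)$ and generator $\xi$.

\begin{lemma}\label{lem:knot}
There is an invariant Stein domain $K_p$, with invariant Liouville form
$\lambda_K$, which is a deformation retract of $\C^2\setminus\{f=0\}$. Its
interior contains an invariant Lagrangian torus $L_K$ with these properties.
\begin{enumerate}
\item The function $H=\lambda_K(\xi)$ vanishes on $L_K$.
\item A meridian $b$ of $\{f=0\}$ and an orbit $h$ form a basis of
$\pi_1(L_K)$. Distinct elements of $\pi_1(L_K)$ are not conjugate in
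$\pi_1(K_p)$.
\item For the trivialization $(f\partial_x,\partial_y)$ we have $\mu(b)=0$ and
$\mu(h)=\pm2p$.
\end{enumerate}
\end{lemma}

Next we describe the domains in which our balls will be embedded. Let
$(V,\lambda_V,\phi)$ be a Weinstein domain of dimension $2n-2$ which is
homotopy equivalent to $S^2$. Let $\pi:Q\to V$ be a principal circle bundle
whose Euler class $e$ generates $H^2(V;\Z)$. Define the \emph{twist} $r$ by
$c_1(V)=re$. Choose a connection $\alpha$ with $d\alpha=\pi^*\beta$, and put
\[
\lambda=\pi^*\lambda_V+s\alpha\qquad\text{on }Q\times[-\epsilon,\epsilon],
\]
where $s$ is the last coordinate. For small $\epsilon$ this is a Liouville
form. Its Liouville field is $s\partial_s$ plus the horizontal lift of the
vector field dual to $\lambda_V$ under $d\lambda_V+s\beta$. Hence for small
$\epsilon$ it is gradient-like for $\Phi=\phi\circ\pi+\kappa s^2$, for any
$\kappa>0$.

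Take $c$ slightly smaller than $\phi(\partial V)$, and take $\kappa$ so large
that
\[
P=\{\Phi\leq c\}
\]
lies in $\{|s|<\epsilon\}$. After the usual perturbation near the critical
circles, $P$ is a Weinstein domain. We call it a \emph{ruled domain of twist
$r$}. It is homotopy equivalent to $S^3$.

If $\mathcal L$ is the line bundle of $Q$, then
$TV\cong\mathcal L^{r}\oplus\C^{n-2}$. The tautological section of
$\pi^*\mathcal L$ therefore trivializes $\pi^*TV$, and together with
$\partial_s$ it gives a trivialization $\tau_P$ of the tangent bundle of
$Q\times(-\epsilon,\epsilon)$.

\begin{theorem}\label{thm:obstruction}
Let $P$ be a ruled domain of twist $r\geq n-1$, and let $W$ be a ball such
that $\partial W$ has a contact type embedding in $\widehat P$. Then every
taut torus $L\subset\widehat W$ has a class $\gamma\in\pi_1(L)$ with
\[
|\mu(\gamma)-2r|\leq n-1.
\]
\end{theorem}

We prove this in Section \ref{sec:spheres}.

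\section{Proof of the main theorem}

\subsection{Construction of the examples}

For $k\geq2$ let $U_p^k$ be the Weinstein domain with completion
$\widehat K_p\times T^*T^{k-2}$. It contains the Lagrangian torus
$L_K\times T^{k-2}$. Let $\tau$ be the product of the trivialization in Lemma
\ref{lem:knot} with the translation invariant trivialization of $T^*T^{k-2}$.
All Maslov numbers of the torus with respect to $\tau$ lie in $2p\Z$. Since
$K_p$ has the homology of a circle, $H^k(U_p^k;\Z)=0$.

\begin{lemma}\label{lem:contractible}
$U_p^k$ is a subdomain of a contractible Weinstein domain $B_p^k$ over which
$\tau$ extends.
\end{lemma}

\begin{proof}
Choose a Legendrian knot in $\partial K_p$ which is homotopic in $K_p$ to the
meridian $b$. Stabilize it until its rotation number with respect to $\tau$ is
zero, and attach a $2$-handle along it. Then $\tau$ extends over the handle.
The meridian normally generates $\pi_1(K_p)$ and generates $H_1(K_p)=\Z$, so
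the result $B_p^2$ is contractible.

Given $B_p^k$, the domain with completion $\widehat B_p^k\times T^*S^1$ has
$U_p^{k+1}$ as a subdomain. Attach a $2$-handle to it along an isotropic
circle generating $\pi_1$. This handle is subcritical, and we can choose the
trivialization of the conformal symplectic normal bundle of the circle so that
$\tau$ extends. The result is $B_p^{k+1}$.
\end{proof}

Apply Theorem \ref{thm:laz} to the cobordism from $\partial U_p^n$ to
$\partial B_p^n$, and keep only the flexible part $F_p$. We obtain a ball
\[
\Sigma_p=U_p^n\cup F_p
\]
over which $\tau$ extends. Let $X_p$ and $X_p'$ be the balls that Theorem
\ref{thm:twins} associates to $\Sigma_p$. Part (1) of Theorem \ref{thm:main}
holds by construction. Since
$U_p^n\hookrightarrow\Sigma_p\hookrightarrow X_p'$, we also have:
\begin{equation}\label{eq:torus}
\widehat{X_p'}\text{ contains a taut torus whose Maslov numbers lie in }2p\Z.
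\end{equation}

\subsection{Embedding the examples in ruled domains}

\begin{lemma}\label{lem:intoruled}
If $r$ is a positive common multiple of $\ell_1,\dots,\ell_j$, then
$\Sigma_{\ell_1}\natural\cdots\natural\Sigma_{\ell_j}\hookrightarrow P$ for
some ruled domain $P$ of twist $r$.
\end{lemma}

\begin{proof}
Let $V_1=B_{\ell_1}^{n-1}\natural\cdots\natural B_{\ell_j}^{n-1}$, which is
contractible. Attach a $2$-handle to $V_1$ so that the result $V$ has $c_1(V)$
equal to $r$ times a generator. If $n=3$, use a Legendrian unknot with
rotation number $r$. If $n>3$, use a suitable framing. Choose the connection
$\alpha$ to be trivial over $V_1$, with fibre coordinate $\theta$, and let $P$
be the resulting ruled domain.

Over $V_1$ we have $\lambda=\lambda_V+s\,d\theta$. The disjoint union of the
$U_{\ell_i}^{n-1}$ is a sublevel set of $\phi$ in $V_1$. The corresponding
sublevel set of $\Phi$ is therefore
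\[
U=U_{\ell_1}^n\sqcup\dots\sqcup U_{\ell_j}^n,
\]
with $\theta$ as the last circle coordinate on each component. So $P=U\cup C$
for a Weinstein cobordism $C$. The inclusion $U\to P$ factors through
$V_1\times S^1\times(-\epsilon,\epsilon)$, and $P$ is simply connected. Hence
this inclusion is null-homotopic.

We now compare $\tau_P$ with $\tau$ on a component $U_\ell^n$. Call a
trivialization of $TU_\ell^n$ \emph{diagonal} if it is homotopic to one
obtained from $\tau$ by multiplying the frame vectors by functions
$U_\ell^n\to\C^*$. Its homotopy class is determined by the class in
$H^1(U_\ell^n;\Z)$ of the product of these functions. This group injects into
$H^1(L;\Z)$, where $L=L_K\times T^{n-2}$. So a diagonal trivialization is
determined by the Maslov class that it gives to $L$.

Trivializations over $V_1$ are unique up to homotopy, so $\tau_P$ is $\tau$
with one vector multiplied by $e^{\pm ir\theta}$. Thus $\tau_P$ is diagonal.
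Its Maslov class agrees with that of $\tau$, except that it takes the value
$\pm2r$ on the $\theta$-circle $\delta$.

For $a\in\Z$ define an automorphism of $\widehat U_\ell^n$ by
\[
\psi_a(k,\theta,s)=\bigl(e^{ia\theta}\cdot k,\ \theta,\ s-aH(k)\bigr),
\qquad k\in\widehat K_\ell,
\]
leaving the other coordinates fixed. We have
$\psi_a^*\lambda_K=\lambda_K+aH\,d\theta$, so $\psi_a$ preserves the Liouville
form. It also preserves $L$, because $H=0$ there. On $\pi_1(L)$ it sends
$\delta$ to $\delta+ah$ and fixes the other generators.

The differential of $\psi_a$ is the linear action of $e^{ia\theta}$ on $\C^2$
composed with a symplectic shear. The shear is homotopic to the identity, by
scaling $a$ in its formula to zero. Hence $\psi_a^*\tau_P$ is diagonal. Its
Maslov number on $\delta$ is $\pm2r+a\mu(h)$, where $\mu(h)=\pm2\ell$. Because
$\ell$ divides $r$, we can choose $a$ to make this zero. Then $\psi_a^*\tau_P$
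is homotopic to $\tau$.

Use such an automorphism on each component to change the identification of $U$
with a subdomain of $P$. The ball
$\Sigma_{\ell_1}\natural\cdots\natural\Sigma_{\ell_j}$ is obtained from $U$ by
attaching the $F_{\ell_i}$ and some $1$-handles, so Lemma \ref{lem:embed}
applies.
\end{proof}

\subsection{Distinguishing the examples}

Suppose that part (2) of Theorem \ref{thm:main} fails for $p$ and
$\ell_1,\dots,\ell_j$. By the Chinese remainder theorem there is an $r\geq n$
which is divisible by every $\ell_i$ and satisfies $r\equiv(p+1)/2\pmod p$.
Each $X_{\ell_i}$ is a subdomain of $\Sigma_{\ell_i}$, so Lemma
\ref{lem:intoruled} gives
\[
X_{\ell_1}\natural\cdots\natural X_{\ell_j}\hookrightarrow
\Sigma_{\ell_1}\natural\cdots\natural\Sigma_{\ell_j}\hookrightarrow P
\]
with $P$ ruled of twist $r$. Hence $\partial X_p'\cong\partial X_p$ has a
contact type embedding in $\widehat P$. By Theorem \ref{thm:obstruction} and
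\eqref{eq:torus}, some multiple of $2p$ lies within $n-1$ of $2r$. But
$2r\equiv p+1\pmod{2p}$, so the distance from $2r$ to $2p\Z$ is $p-1\geq n$.
This is a contradiction.

The last sentence of the theorem follows from (2), since every compact subset
of $\C^n$ embeds in $\widehat X_\ell$. \qed

\section{A common upper bound for two Legendrian spheres}\label{sec:upper}

\subsection{Holes}

Let $g_0(x)=|x|^2-1$, and let
$\Gamma=\{|x|\leq1,\ y=0,\ z=0\}\subset J^1\R^m$.

\begin{defn}
A \emph{hole} in a Legendrian $\Lambda\subset Y$ is a contact embedding into
$Y$ of a neighbourhood of $\Gamma$, under which $\Lambda$ corresponds to
$\Lambda(g_0)$. To \emph{fill} the hole is to replace $g_0$ by a positive
function which agrees with it outside a small neighbourhood of the unit disk.
\end{defn}

We name a hole by the image of $\Gamma$. This is a Legendrian disk which meets
$\Lambda$ exactly along its boundary. The new function can be taken to be
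$\rho\circ g_0$, where $\rho(u)=u$ for $u\geq\eta$, $0<\rho(u)\leq\eta$ for
$u\leq\eta$, and $0\leq\rho'\leq1$. As $\eta\to0$ the two new sheets converge
to $\Gamma$. Therefore \emph{a hole can be filled inside an arbitrarily small
neighbourhood of its disk}. By linear interpolation, the result is independent
of the choices up to Legendrian isotopy. By (L4) there is a regular cobordism
from $\Lambda$ to the filled Legendrian.

The following lemma gives two ways of making a hole in a flat sheet. One of
them can be reached by a cobordism, and the other is loose.

\begin{lemma}\label{lem:models}
There are Legendrians $E^T,E^P\subset J^1\R^m$, each equal to the zero section
outside a compact set and each equipped with a hole, with the following
properties. All homotopies and cobordisms here are trivial outside a compact
set.
\begin{enumerate}
\item Filling either hole gives a Legendrian isotopic to the zero section.
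\item There is a regular cobordism from the zero section to $E^T$. When it is
followed by the filling of the hole, the result is smoothly a product.
\item $E^P$ is loose.
\item There is a Legendrian regular homotopy from $E^T$ to $E^P$ which carries
one hole to the other, compatibly with the parametrizations in (1).
\end{enumerate}
\end{lemma}

\begin{proof}
We start with fronts in the $(x_1,z)$-plane. Create a left cusp on the
$x_1$-axis by a first Reidemeister move. Call its upper branch $A$ and its
lower branch $B$. Make another first Reidemeister move on $B$, pointing
downwards. Now $B$ is crossed by a new strand $B'$, and it ends as the upper
branch of a right cusp whose lower branch we call $C$. Push this right cusp up
through $B'$ by a second Reidemeister move. The result is shown in Figure
\ref{fig:front}. Near either end of $B$ no strand lies between $A$ and $B$.
Near the right cusp the strands $A$, $B$, $C$ are consecutive.

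\begin{figure}[ht]
\begin{tikzpicture}[scale=0.95]
\draw (0,0) .. controls (1,0) and (1.5,1.2) .. (3,1.2) -- (7.6,1.2)
  node[right]{$A$};
\draw (0,0) .. controls (1,0) and (1.3,-0.3) .. (2.5,-0.3)
  .. controls (4,-0.3) and (4.2,0.3) .. (5.3,0.3)
  .. controls (6.1,0.3) and (6.2,-0.1) .. (7,-0.1);
\draw (7,-0.1) .. controls (6.2,-0.1) and (6,-0.6) .. (5,-0.9)
  .. controls (3.5,-1.35) and (3.2,-1.5) .. (2.8,-1.3)
  .. controls (2.4,-1.1) and (2.2,-1) .. (1.8,-1);
\draw (1.8,-1) .. controls (2.6,-1) and (2.8,0.5) .. (3.5,0.5)
  .. controls (4.2,0.5) and (4.4,-1.6) .. (5.6,-1.6) -- (7.6,-1.6)
  node[right]{$B'$};
\node at (4.9,0.55) {$B$};
\node at (6.1,-0.8) {$C$};
\draw[dotted,thick] (1.4,-0.2) -- (1.4,0.65);
\draw[dotted,thick] (5.9,0.2) -- (5.9,1.2);
\node at (1.4,-0.55) {$\Delta_0$};
\node at (5.9,1.5) {$\Delta_1$};
\end{tikzpicture}
\caption{A cross-section of $E$, with the positions of the two holes.}
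\label{fig:front}
\end{figure}

Let $k_u$, $u\in[0,1]$, be the isotopy of fronts just described. Write
$x=(x_1,x')$, and let $\chi(x')$ be a cutoff function equal to $1$ on a disk
$D(R)$ of large radius $R$. Let $E$ be the Legendrian whose front is
$k_{\chi(x')}$ over each $x'$. Scaling $\chi$ to zero gives a Legendrian
isotopy from $E$ to the zero section. Over $D(R)$ the front of $E$ is the
product of Figure \ref{fig:front} with $D(R)$. There we write the sheets $A$
and $B$ as
\[
z=c(x_1)\pm g(x_1)^{3/2},
\]
where $g$ changes sign at the left cusp.

Let $\Delta\subset\R^m$ be a smooth convex body which is thin in the $x_1$
direction, lies between the two ends of $B$, and is a product with an interval
over $D(R/2)$. Decrease $g$ in a small neighbourhood of $\Delta$, so that it
becomes negative exactly on the interior of $\Delta$ there and vanishes
transversally on $\partial\Delta$. Do this independently of $x'$ over
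$D(R/2)$, and leave all other sheets alone. We get an immersed Legendrian
$E_\Delta$. It is embedded if no sheet lies between $A$ and $B$ near $\Delta$.
In that case it has a hole over $\Delta$, and filling the hole gives back $E$
up to isotopy.

Translate $\Delta$ in the $x_1$ direction, from a position $\Delta_0$ near the
left cusp to a position $\Delta_1$ near the right cusp. Put $E^T=E_{\Delta_0}$
and $E^P=E_{\Delta_1}$. This proves (1) and (4). For the compatibility in (4),
note that each $E_\Delta$ with its hole filled is identified with $E$ by
projecting the sheets $A$ and $B$ to the base.

For (2), first isotope $E$ by removing from $\{g\geq0\}$ a finger which starts
at the left cusp edge and ends by covering $\Delta_0$. Then close the neck of
the finger with an $(m-1)$-handle. By (L4) this gives a regular cobordism from
$E$ to $E^T$. If we go on to fill the hole, the region $\{g_u(x)\geq0\}$ swept
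out in $(x,u)$-space is a product with a dent in its side. It is isotopic to
the product relative to its ends, and so its double is a product.

For (3), look at $E^P$ over $D(R/2)$, from the middle of $\Delta_1$ to just
beyond the right cusp. The sheet $C$ turns back into $B$ at that cusp, and $B$
turns back into $A$ at the edge of the hole. No other sheet comes between
them. So the front contains the product of a fixed zigzag with $D(R/2)$. For
large $R$ this is a loose chart \cite{Mur}, \cite[\S7.7]{CE}.
\end{proof}

By the scaling $(x,y,z)\mapsto(\eta x,\eta y,\eta^2z)$, everything in Lemma
\ref{lem:models} can be implanted in an arbitrarily small neighbourhood of any
point of any Legendrian.

\subsection{Proof of Theorem \ref{thm:upper}}

Fix two points $a,b\in S^m$. Let $\Lambda_i^{TP}$ be obtained from $\Lambda_i$
by implanting $E^T$ at $a$ and $E^P$ at $b$. Define $\Lambda_i^{PT}$ by
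exchanging the two models. By Lemma \ref{lem:models}(4) all of these are
parametrized by one connected manifold $S$. It contains two disjoint spheres
$s_a$ and $s_b$, which are the boundaries of the holes.

\smallskip
\textbf{Step 1: $\Lambda_1^{TP}$ is Legendrian isotopic to $\Lambda_2^{PT}$.}
Run the regular homotopy of Lemma \ref{lem:models}(4) forwards at $a$ and
backwards at $b$. This joins $\Lambda_1^{TP}$ to $\Lambda_1^{PT}$. The two
contributions to the index cancel.

By (L1) there is a Legendrian regular homotopy of index zero from $\Lambda_1$
to $\Lambda_2$. Generically its double points avoid $a$ and $b$. We can then
carry sufficiently small copies of the two models along it without creating
any new double points. This joins $\Lambda_1^{PT}$ to $\Lambda_2^{PT}$ with
index zero.

So $\Lambda_1^{TP}$ and $\Lambda_2^{PT}$ are formally isotopic by (L1). Both
contain a copy of $E^P$, so both are loose, and (L2) applies.

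\smallskip
\textbf{Step 2: two disjoint holes.}
After a contact isotopy, $\Lambda_1^{TP}$ and $\Lambda_2^{PT}$ are the same
parametrized Legendrian $\Lambda_0$. From the first description, $\Lambda_0$
has a hole $\Gamma_b$ with boundary $s_b$, namely the hole of $E^P$. From the
second description it has a hole $\Gamma_a$ with boundary $s_a$, again the
hole of $E^P$.

Each of these disks meets $\Lambda_0$ only along its boundary, and the
boundaries are disjoint. Hence $\Gamma_a\cap\Gamma_b$ is a compact set
disjoint from $\Lambda_0$. The disks have dimension $m$ and $Y$ has dimension
$2m+1$. So a small contact isotopy supported away from $\Lambda_0$ moves
$\Gamma_a$ off $\Gamma_b$.

Fill the two holes inside disjoint neighbourhoods, and call the result
$\Lambda$. Let $\Lambda_0[b]$ be the result of filling only $\Gamma_b$. Then
$\Gamma_a$ is a hole in $\Lambda_0[b]$, and filling it gives $\Lambda$. The
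same holds with $a$ and $b$ exchanged.

\smallskip
\textbf{Step 3: the concordances.}
By Lemma \ref{lem:models}(1), $\Lambda_0[b]$ is Legendrian isotopic to
$\Lambda_1$ with $E^T$ implanted at $a$. So Lemma \ref{lem:models}(2) gives a
regular cobordism from $\Lambda_1$ to $\Lambda_0[b]$. Follow it by the filling
of $\Gamma_a$. This gives a regular cobordism $C_1$ from $\Lambda_1$ to
$\Lambda$.

As an abstract manifold, the cobordism that fills a hole depends only on the
parametrized boundary of the hole, and not on the position of its disk. The
boundary of $\Gamma_a$ is $s_a$, which is also the boundary of the hole in the
copy of $E^T$ at $a$. By Lemma \ref{lem:models}(2) and (4), $C_1$ is therefore
a product. The induced parametrization of $\Lambda$ is the one obtained by
filling both holes of $S$ abstractly.

Exchanging the roles of $a$ and $b$ gives a regular concordance $C_2$ from
$\Lambda_2$ to $\Lambda$, which induces the same parametrization. \qed

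\section{Two fillings of one contact sphere}

In this section we prove Theorem \ref{thm:twins}.

\begin{lemma}\label{lem:formal}
Let $f_0,f_1:D^n\to\Sigma$ be Lagrangian embeddings with Legendrian boundary
in a ball $\Sigma$. Then their boundaries are formally Legendrian isotopic.
\end{lemma}

\begin{proof}
The codimension is at least $3$. So by the $h$-cobordism theorem, each $f_i$
is the standard embedding composed with an orientation preserving
diffeomorphism from the standard $2n$-ball to $\Sigma$ \cite{Smale}. Any two
such diffeomorphisms are isotopic \cite{Cerf}. Hence there is a smooth isotopy
$f_t$ of embeddings taking $\partial D^n$ transversally to $\partial\Sigma$.

By a formal structure on $f_t$ we mean a homotopy of monomorphisms from $df_t$
to a Lagrangian monomorphism, which along $\partial D^n$ is the sum of the
outward normal and a formal Legendrian structure. Let $V_{k,l}$ denote the
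Stiefel manifold of $l$-frames in $\R^k$. At an interior point the space of
choices is the homotopy fibre of $U(n)\to V_{2n,n}$. This fibre is connected,
because $V_{2n,n}$ is simply connected. At a boundary point the space of
choices is the homotopy fibre of $U(n-1)\to V_{2n-1,n-1}$.

The inclusion of the second homotopy fibre in the first is a homotopy
equivalence. Indeed $U(n-1)\subset U(n)$ and $V_{2n-1,n-1}\subset V_{2n,n}$
are the fibres of compatible fibrations over $S^{2n-1}$. Since $D^n$ is
contractible, the space of formal structures on $f_t$ is therefore connected.
Transport the tautological formal structure of $f_0$ along the isotopy, join
the result to that of $f_1$, and restrict to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twins}]
By Theorems \ref{thm:laz} and \ref{thm:flex}, $\Sigma$ is obtained from the
standard ball by attaching an $(n-1)$-handle and a single $n$-handle $H_1$.
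Away from the belt sphere of $H_1$, add a cancelling pair consisting of an
$(n-1)$-handle and an $n$-handle $H_2$. We can now write
\[
\Sigma=\Sigma_1\cup H_1=\Sigma_2\cup H_2 .
\]
Here $\Sigma_1$ is homotopic to a subcritical domain, so $\W(\Sigma_1)=0$. The
domain $\Sigma_2$ is a copy of $\Sigma$ with an $(n-1)$-handle attached.

Let $\Lambda_i\subset\partial\Sigma$ be the belt sphere of $H_i$. It bounds
the co-core, so $\Lambda_1$ and $\Lambda_2$ are formally isotopic by Lemma
\ref{lem:formal}. Apply Theorem \ref{thm:upper} and (L3). We get Weinstein
cobordisms $A_1$ and $A_2$, both homotopic to the trivial one, such that the
handles of $A_i$ are attached away from $\Lambda_i$ and
\begin{equation}\label{eq:pairs}
(\partial_+A_1,\Lambda_1)\cong(\partial_+A_2,\Lambda_2).
\end{equation}
The handles of $A_i$ miss the belt sphere of $H_i$, so they can be attached
before $H_i$. Put $Z_i=\Sigma_i\cup A_i$. Then
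\[
Z_i\cup H_i=\Sigma\cup A_i .
\]
The boundary of $Z_i$ is obtained from $\partial_+A_i$ by undoing the contact
surgery whose belt sphere is $\Lambda_i$. This operation depends only on the
parametrized Legendrian sphere. So \eqref{eq:pairs} gives a contactomorphism
$\partial Z_1\cong\partial Z_2$.

We claim that $\W(Z_1)=0$. As $A_1$ is homotopic to the trivial cobordism,
there is an exact symplectomorphism from the completion of $\Sigma\cup A_1$ to
$\widehat\Sigma$ which is the identity on $\Sigma$ and is cylindrical at
infinity. It takes the co-cores of $A_1$ to Lagrangians disjoint from
$\Sigma$, and hence from the skeleton. By (W2) these co-cores are zero in
$\W(\Sigma\cup A_1)$. By (W3) they are also zero in its quotient $\W(Z_1)$.
Using (W3) again, the quotient of $\W(Z_1)$ by these zero objects is
$\W(\Sigma_1)=0$. This proves the claim.

Now apply Theorem \ref{thm:laz} to the cobordism $H_1$ from $\partial Z_1$ to
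$\partial(\Sigma\cup A_1)$, and let $F$ be its flexible part. Define
\[
X=Z_1\cup F,\qquad X'=Z_2\cup F,
\]
where the second gluing uses $\partial Z_1\cong\partial Z_2$. These two
domains have the same boundary. The domain $X$ is a subdomain of
$\Sigma\cup A_1\simeq\Sigma$ with smoothly trivial complement, so it is a
ball. By (W4) we have $\W(X)=\W(Z_1)=0$, and so $SH_*(X;\Z)=0$. The domain
$X'$ has $\Sigma_2$, and hence $\Sigma$, as a subdomain.

It remains to see that $X'$ is a ball. It is a Weinstein domain bounded by a
sphere. So it is simply connected, and its reduced homology is free and
concentrated in degree $n$. Each $Z_i$ is a ball with one $n$-handle removed,
so $\chi(X')=\chi(X)=1$. Hence $X'$ is contractible.
\end{proof}

\section{Holomorphic spheres and Maslov numbers}\label{sec:spheres}

In this section we prove Theorem \ref{thm:obstruction}, using the notation of
Section \ref{sec:ruled}.

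\subsection{The sphere bundle}

Collapse the circle fibres of $Q\times[-\epsilon,\epsilon]$ at
$s=\pm\epsilon$. This symplectic cut is a sphere bundle
$\pi:(M,\omega)\to V$ with two disjoint sections $D_+$ and $D_-$. Let
$D=D_+\cup D_-$. On $M\setminus D$ we have $\omega=d\lambda$.

The determinant of $\tau_P$ is a nowhere vanishing section $\sigma$ of
$\det TM$ over $M\setminus D$. The vector $\partial_s$ winds once around each
section. The $r$-th power of the tautological section winds $r$ times around
one of them and $-r$ times around the other. We label the sections so that
$\sigma$ winds $1\pm r$ times around $D_\pm$.

Choose a compatible almost complex structure $J_V$ on $V$ which is of contact
type on the collar $\{\phi>c\}$. We may assume that $\phi$ is the radial
coordinate there. Let $J_0$ be the almost complex structure on $M$ which is
the lift of $J_V$ on horizontal spaces, and is a rotation invariant complex
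structure on the fibres. For small $\epsilon$ it is tamed by $\omega$. The
projection $\pi$ is holomorphic and $D_\pm$ are complex hypersurfaces. As $V$
is exact, every non-constant $J_0$-holomorphic sphere covers a fibre. The
fibres are regular, since their normal Cauchy--Riemann operator is the
standard one on a trivial bundle.

Using the Liouville flow, we may assume that $Y=\partial W$ is embedded in the
interior of $P$. It bounds a compact region $\Omega\subset P$. Because
$H^1(Y)=0$, we can change $\lambda$ by an exact form, supported near $Y$, so
that it restricts to a contact form for $Y$. By Stokes' theorem $Y$ is then
the convex boundary of $\Omega$.

Replace $\Omega$ by a suitably rescaled copy of $W$, together with a piece of
the symplectization of $Y$. This changes $P$ and $M$ into manifolds $P'$ and
$M'$. The form $\lambda$ extends to a primitive on $M'\setminus D$. Since
$H^1(Y)=0$, the section $\sigma$ extends over $W$ without zeros. Thus for any
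closed surface $u$ in $M'$,
\begin{equation}\label{eq:classes}
\begin{aligned}
\omega(u)&=2\pi\epsilon\,(u\cdot D_++u\cdot D_-),\\
c_1(u)&=(1+r)\,u\cdot D_++(1-r)\,u\cdot D_- .
\end{aligned}
\end{equation}
We call $(u\cdot D_+,u\cdot D_-)$ the \emph{type} of $u$.

\subsection{A sphere through every point}

Let $\J$ be the space of tame almost complex structures on $M'$ which agree
with $J_0$ outside the interior of $P'$.

\begin{lemma}\label{lem:sphere}
For every $J\in\J$ and every $w\in P'$ there is a non-constant $J$-holomorphic
sphere through $w$ of type $(1,1)$, $(1,0)$ or $(0,1)$. It does not meet the
collar $N=\pi^{-1}\{\phi>c\}$.
\end{lemma}

\begin{proof}
By the maximum principle for $\phi\circ\pi$, a non-constant sphere which meets
$N$ stays in $N$, and so it covers a fibre. In particular the spheres not
contained in $N$ stay in a fixed compact set, and Gromov compactness applies.

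No non-constant sphere lies in $D$. By positivity of intersections and
\eqref{eq:classes}, the type of a non-constant sphere is therefore a non-zero
pair of non-negative integers. Spheres of the three types in the statement are
simple. A simple sphere that misses the interior of $P'$ is a fibre. Hence for
generic $J\in\J$ all simple spheres are regular.

Take such a $J$. Spheres of type $(0,1)$ have $c_1=1-r$, so they form a moduli
space of dimension $2n-4-2r<0$. There are none. It follows that spheres of
type $(1,1)$ cannot degenerate. They have $c_1=2$, so their moduli space with
one marked point is a manifold of dimension $2n$, and its evaluation map to
$M'$ is proper. Over $N$ this map is a diffeomorphism. Since $M'$ is
connected, the map has degree one modulo $2$, and so it is onto.

For arbitrary $J$, approximate by generic structures, and take a non-constant
component through $w$ of the limiting stable curve.
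\end{proof}

\subsection{Stretching the neck}

Let $L\subset U$ be the taut torus and its Liouville domain. After rescaling,
$U$ is exactly embedded in the interior of $W$. Choose a flat metric on $L$
and a Weinstein neighbourhood of $L$ in the interior of $U$.

Choose $J\in\J$ which is of contact type near $\partial U$ and is adapted to
stretching the neck along the boundary of this neighbourhood. Take $J$ generic
in the rest of $U$. For the almost complex structures obtained by stretching,
Lemma \ref{lem:sphere} gives spheres through a fixed point of $L$. They have
bounded area by \eqref{eq:classes}.

A subsequence converges to a holomorphic building of genus zero
\cite{BEHWZ,CM}. Its components lie in $T^*L$, in the symplectization of the
unit cotangent bundle, and in $M'\setminus L$. Their punctures are asymptotic
to closed geodesics, none of which is contractible in $L$. The total
intersection number of the building with each of $D_+$ and $D_-$ is at most
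one.

A component in $M'\setminus L$ which misses $D$ is contained in $U$. Indeed,
it lies in the exact manifold $M'\setminus D$, in which $U$ is exactly
embedded, and all of its ends lie in $U$. So the integrated maximum principle
\cite[Lemma 7.2]{AS1} applies to the part of it outside $U$. Since $\pi_1(L)$
injects into $\pi_1(U)$, we conclude that \emph{every plane in the building
meets $D$}. Every non-constant closed component meets $D$ as well.

The building passes through $L$, and $T^*L$ contains no non-constant spheres,
so there is at least one breaking orbit. The breaking orbits cut the sphere
into pieces, which are the vertices of a tree with at least two leaves. Each
leaf contains a plane, and each plane meets $D$. Hence there are exactly two
leaves. They are planes $u_+$ and $u_-$ in $M'\setminus L$, where $u_\pm$
meets $D_\pm$ once and misses $D_\mp$.

All other pieces are cylinders which miss $D$, so they lie in $U$. Compactify
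$u_\pm$ to disks with boundary classes $\gamma_\pm\in\pi_1(L)$. The chain of
cylinders is a free homotopy in $U$ from $\gamma_+$ to $-\gamma_-$. Because
$L$ is taut, $\gamma_+=-\gamma_-$.

The planes $u_\pm$ are simple, since they meet $D$ once. They pass through the
region where $J$ is generic, so they are regular. For a flat metric, the
moduli space of unparametrized planes near a regular plane $u$ has dimension
$n-3+\mu(u)$, where $\mu(u)$ is the Maslov index of the compactified disk
\cite[\S\S2--3]{CM}. Computing this index with the section $\sigma$, we get
\[
3-n\leq\mu(u_\pm)=\mu(\gamma_\pm)+2(1\pm r).
\]
Put $\gamma=\gamma_-$. The inequality for $u_-$ says that
$\mu(\gamma)\geq2r-(n-1)$. The inequality for $u_+$ says that
$\mu(\gamma)\leq2r+(n-1)$. This proves Theorem \ref{thm:obstruction}. \qed

\section{Torus knot complements}\label{sec:knot}

Here we prove Lemma \ref{lem:knot}. Put $q=p+2$, so that $f=x^2-y^q$ has
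weight $2q$. On $\C^2\setminus\{f=0\}$ consider
\[
\varphi=|x|^2+|y|^2+|f|^{-2}.
\]
This function is invariant, exhausting and strictly plurisubharmonic. It is
semi-algebraic, so it has finitely many critical values. Let $K_p$ be a
sufficiently large sublevel set, with $\lambda_K=-d^c\varphi$. A perturbation
of $\varphi$ in the interior makes it a Weinstein domain.

The circle action extends to $\C^*$. Up to a constant factor, $H$ is the
derivative of $\varphi$ along the orbits of $\R_{>0}$. On such an orbit
$\varphi$ has the form
\[
|x|^2e^{2qu}+|y|^2e^{4u}+|f|^{-2}e^{-4qu},\qquad u\in\R,
\]
which is strictly convex and proper. So $H$ vanishes exactly once on each
orbit.

On $\{xy\neq0\}$ we use the coordinates
\[
v=f/y^q,\qquad t=x/y^{(q-1)/2}.
\]
Then $y=t^2/(1+v)$. The $\C^*$-action fixes $v$ and has weight one on $t$.
Define
\[
L_K=\{H=0,\ |v|=1/2\}.
\]
This is a torus of the form $\{|v|=1/2,\ |t|=\rho(v)\}$, and it lies in the
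interior of $K_p$ if the sublevel set is large. It is invariant and $H$ is
constant on it, so it is Lagrangian. Its $v$-circle $b$ is a meridian of the
curve $\{v=0\}$, and its $t$-circle $h$ is an orbit.

The torus $L_K$ is isotopic through totally real tori to
$\{|v|=1/2,\ |t|=1\}$. The volume form which takes the value $1$ on the frame
$(f\partial_x,\partial_y)$ is
\[
\frac{dx\wedge dy}{f}
=t^{2-q}(1+v)^{(q-3)/2}\,\frac{dv}{v}\wedge\frac{dt}{t}.
\]
The Maslov class is, up to sign, twice the winding number of the coefficient
$t^{2-q}(1+v)^{(q-3)/2}$. Hence $\mu(b)=0$ and $\mu(h)=\pm2(q-2)=\pm2p$.

Finally, suppose that $b^ih^j$ and $b^{i'}h^{j'}$ are conjugate in
$\pi_1(K_p)$. The quotient of $\C^2\setminus\{f=0\}$ by $\C^*$ is the
$v$-sphere with a puncture at $0$ and cone points of orders $2$ and $q$. This
gives a homomorphism $\pi_1(K_p)\to\Z/2*\Z/q$. It kills $h$, and it sends $b$
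to a product $g_1g_2$ of generators of the two factors.

Cyclically reduced words of length at least two in a free product are
conjugate only if they are cyclic permutations of each other. As
$g_2\neq g_2^{-1}$, distinct powers of $g_1g_2$ are not conjugate. So $i=i'$.
The winding number of $f$ on $b^ih^j$ is $i+2qj$, and so $j=j'$. \qed

\appendix

\section{Embedding flexible cobordisms}\label{app:flex}

\begin{proof}[Proof of Lemma \ref{lem:embed}]
Homotope the trivializations so that they agree over $U$, and extend the
inclusion $U\to P$ to a continuous map $\Sigma\to P$. The trivializations
cover this map by a complex bundle map $G:T\Sigma\to TP$ which is the identity
over $U$. We first show that $G$ is homotopic, through real fibrewise
isomorphisms fixed over $U$, to the differential of a smooth embedding.

Attach smooth $1$-handles and $2$-handles to $U$ inside $\Sigma$, so as to
obtain a connected and simply connected domain $U_1$. Its boundary is also
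simply connected, and $H^j(U_1;\Z)=0$ for $j\geq n$. By Smale's theorem on
minimal handle decompositions \cite{Smale}, $U_1$ is a regular neighbourhood
of a complex of dimension at most $n-1$.

By Hirsch's immersion theorem, $G$ is homotopic relative to $U$ to the
differential of an immersion $g_0:\Sigma\to P$. The cores of the new handles
have dimension at most $2$, and $U$ retracts onto its skeleton, which has
dimension at most $n$. So by general position we may assume that $g_0$ embeds
$U_1$.

Shrinking the ball $\Sigma$ gives a regular homotopy $g_u$ from $g_0$ to an
embedding $g_1$. Since $2(n-1)+1<2n$, general position lets us assume that
$g_u$ restricts to an isotopy of $U_1$. Extend this isotopy to an ambient
isotopy $\Psi_u$ of $P$. Then $\Psi_u^{-1}\circ g_u$ is a regular homotopy,
fixed on $U_1$, from $g_0$ to an embedding $g$. This is the embedding we
wanted.

The complement of the ball $g(\Sigma)$ in $P$ has a handle decomposition of
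indices at most $n$, because $P$ does. By Theorem \ref{thm:flex}, the flexible
structure on $g(F)$ extends to a flexible structure on the whole cobordism
$C$, in the same homotopy class of non-degenerate $2$-forms as the given
structure. By the uniqueness part of that theorem, this flexible structure is
homotopic to the flexible part of $C$ provided by Theorem \ref{thm:laz}. Hence
$\Sigma=U\cup F$ is a subdomain of $P$.
\end{proof}

\end{document}
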